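\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage,hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fid}{Fid}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1:}\ }

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
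\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{nota}[equation]{Notation}
\newtheorem{facts}[equation]{Facts}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\title{Modular superselection sectors without Haag duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cone von Neumann algebras of a pure state of a 2D quantum spin system whose mutual information decays summably.
We assume no form of Haag duality and no translation invariance.
We show that a local form of Haag duality holds automatically in an open dense set of directions, and that each component of this set carries a unitary modular tensor category of superselection sectors.
The categories of different components are Witt equivalent.
Finally, when this set is the whole circle, we show that any failure of Haag duality for generic cones is caused by a single non-abelian anyon or twist defect.
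\end{abstract}

\maketitle

\section{Introduction}

In the operator algebraic approach to topological order, the anyons of an infinite spin system are read off from the von Neumann algebras of cones.
Place a copy of $\bbC^d$, $d\geq 2$, on each site of $\Gamma:=\bbZ^2+(\frac12,\frac12)$, and let $\fA_\Lambda$ be the $\mathrm C^*$-algebra generated by the sites in $\Lambda\subseteq\Gamma$.
Let $(\pi,H,\Omega)$ be the GNS representation of a pure state $\omega$ on $\fA:=\fA_\Gamma$.
A set of directions $E\subseteq S^1$ determines a set of sites $\Lambda_E:=\{v\in\Gamma: \arg v\in E\}$ and two factors
$$
A(E):=\pi(\fA_{\Lambda_E})''
\qquad\subseteq\qquad
\hA(E):=A(E^c)'.
$$
When $J$ is an arc, $\Lambda_J$ is a cone, and the equality $A(J)=\hA(J)$ is called \emph{Haag duality}.

The articles \cite{Naa11,FN15,Oga22,BBC} build a braided tensor category of superselection sectors from this equality or a weakened form of it.
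The construction of \cite{BBC} needs little else: it applies to Haag dual families of von Neumann algebras indexed by a large class of posets.
Haag duality has been proved for Levin--Wen models \cite{OPR25,NPW26} and, for suitable cones, under the entanglement bootstrap axioms \cite{KO26}.
It has also been characterized by uniqueness of purifications \cite{vLSW26} and by the vanishing of a conditional mutual information \cite{LvL26}.

Two difficulties remain.
First, Haag duality can fail for gapped ground states.
Wallick and Wilming \cite{WW26} show that one non-abelian anyon destroys it, even in its approximate form.
Second, the general constructions do not show that the sectors have duals, are finite in number, or braid non-degenerately.
For conformal nets these properties follow from Haag duality, the split property, strong additivity, and finiteness of an index \cite{KLM01}.

In this article we derive the anyon theory from decay of correlations alone.
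Write $\MI(X:Y)$ for the mutual information in the state $\omega$.
Our only hypothesis is the following.
\begin{enumerate}[label=(MI)]
\item\label{MI}
There is a non-increasing $f:[0,\infty)\to[0,\infty)$ with $\int_0^\infty rf(r)\,dr<\infty$ such that, for all disjoint finite $X,Y\subset\Gamma$,
$$
\MI(X:Y)\leq \sum_{x\in X} f(\dist(x,Y)).
$$
\end{enumerate}
This is an area law with summable tails.
It requires no homogeneity, so the state may contain several phases and interfaces between them (see Example \ref{ex:wedge}).

Since Haag duality cannot be expected, we look for a local version.
Write $A(a,b)$ for the algebra of the arc $[a,b)$.
We call an open arc $I$ \emph{dual} if for all but countably many $x\in I$,
\begin{equation}\label{eq:dual}
A(a,b)\cap A(x,b)'=A(a,x)
\quad\text{and}\quad
A(a,b)\cap A(a,x)'=A(x,b)
\qquad\forall\, a<x<b\text{ in }I.
\end{equation}
Let $U\subseteq S^1$ be the union of the dual arcs.
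We call the directions outside $U$ \emph{walls}.
In Theorems \ref{A}--\ref{D}, $\omega$ is any pure state satisfying \ref{MI}.

\begin{thmalpha}\label{A}
There is a constant $c$, depending only on $f$, such that $[\hA(E):A(E)]\leq e^{nc}$ whenever $E$ is a union of $n$ arcs.
The open set $U$ is dense in $S^1$, and every open arc contained in $U$ is dual.
\end{thmalpha}

Local duality is enough to define superselection sectors which can be transported within a component of $U$ (Definition \ref{def:sector}).

\begin{thmalpha}\label{B}
On each component $I$ of $U$, every superselection sector is a direct sum of simple ones, and the finite direct sums form a unitary modular tensor category $\cC_I$ of global dimension at most $e^{2c}$.
\end{thmalpha}

When Haag duality does hold, $U=S^1$ and we recover the category of \cite{BBC} (Remark \ref{rem:BBC}).
In general, different components can carry different categories, and two components can be separated by a complicated closed set of walls.

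\begin{thmalpha}\label{C}
For any two components $I_1,I_2$ of $U$, the category $\cC_{I_1}^{\mathrm{rev}}\boxtimes\cC_{I_2}$ contains a Lagrangian algebra.
Hence $\omega$ has a well-defined class in the Witt group of \cite{DMNO13}.
\end{thmalpha}

For instance, if $\omega$ is a product state on one cone, then every $\cC_I$ is a Drinfeld center.
Gapped interfaces are expected to obey this constraint \cite{KK12,FSV13}.
A related criterion for abstract nets, in which modularity is a hypothesis, appears in \cite{Wan26}.

Our last result is a converse to \cite{WW26}.

\begin{thmalpha}\label{D}
Suppose there are no walls, and write $\cC$ for the category of Theorem \ref{B}.
Then $\mu:=[\hA(J):A(J)]$ is the same for all arcs $J$ whose endpoints avoid a certain countable set.
The inclusion determines an invertible $\cC$-module category $\cM$, equivalently a braided autoequivalence $\phi$ of $\cC$, and a simple object $X\in\cM$ with
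$$
\mu=\dim(X)^2.
$$
If $\phi$ is trivial, there is an irreducible representation $\pi_0$ of $\fA$ satisfying Haag duality for all these arcs, and $\pi$ is a simple superselection sector of $\pi_0$ of dimension $\sqrt\mu$.
\end{thmalpha}

For non-trivial $\phi$, the objects of $\cM$ are the twist defects of \cite{BBCW19}.
As far as we know, these results are new even for states with zero correlation length.
We do not derive \ref{MI} from a spectral gap, and we do not describe the walls beyond Theorem \ref{C}.

\subsection{Axioms for a net of finite index}

Only \S\ref{sec:spin} uses the lattice.
Call a non-empty proper finite union of half-open arcs a \emph{region}, and call two regions \emph{separated} if their closures are disjoint.
A \emph{net of finite index} assigns to each region $E$ a properly infinite von Neumann algebra $A(E)$ on a fixed separable Hilbert space $H$, subject to the following axioms.
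\begin{enumerate}[label=(N\arabic*)]
\item\label{N1}
\underline{Locality and additivity:}
Algebras of disjoint regions commute, and $A(E\cup F)=A(E)\vee A(F)$, where $A(S^1):=B(H)$.

Thus $A(E)\subseteq\hA(E):=A(E^c)'$ is an irreducible inclusion of factors.
\item\label{N2}
\underline{Split property:}
For separated $E,F$, multiplication extends to an isomorphism $A(E)\vt A(F)\cong A(E\cup F)$.
\item\label{N3}
\underline{Finite index:}
The index $\mu(E):=[\hA(E):A(E)]$ is bounded by a finite constant depending only on the number of components of $E$.
\end{enumerate}

In \S\ref{sec:local} we find dual arcs.
Each failure of \eqref{eq:dual} multiplies a certain bounded index by at least $2$, so failures cannot occur in every subarc.
In \S\ref{sec:modular} we adapt the two-interval method of Kawahigashi, Longo and M\"uger \cite{KLM01} and the nets of subfactors of Longo and Rehren \cite{LR95} to a setting with no Haag dual vacuum and no modular covariance.
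The two-interval index was first used for spin systems by Naaijkens \cite{Naa13} and was related to entropy in \cite{FNO17}.
In \S\ref{sec:walls} we treat walls and point defects.
In \S\ref{sec:spin} we verify the axioms by bounding a conditional mutual information of the kind studied in \cite{SKK20,LvL26}.
Exact duality for generic cones also appears in \cite{LvLN26}, where it is deduced from approximate Haag duality.

\section{Nets of algebras of finite index}

Until \S\ref{sec:spin}, $A$ is a net of finite index.

\begin{nota}
Arcs are half-open unless we say otherwise.
Inequalities and the words `left' and `right' refer to the counterclockwise order along a proper closed arc.
We write $JK$ for a union of consecutive arcs, always assumed to be an arc again.
We write $K\Subset I$ if $K$ is separated from $I^c$.
Expectations are normal conditional expectations.
\end{nota}

\subsection{Subfactors}

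The following facts are standard; see \cite{Jon83,Kos86,PP86,Lon89,ILP98,BKLR15}.
We mostly apply them to algebras lying between $A(E)$ and $\hA(E)$ for some region $E$.

\begin{facts}
Let $\iota: N\hookrightarrow M$ be an irreducible finite index inclusion of properly infinite factors.
\begin{enumerate}[label=(SF\arabic*)]
\item\label{SF1}
There is a unique expectation $\cE:M\to N$.
The index is the least $\lambda$ for which $\lambda\cE-\id$ is positive, or equivalently completely positive.
It equals $[N':M']$ and is either $1$ or at least $2$.
Intermediate von Neumann algebras are factors of finite index in $M$, and the index is multiplicative.
In particular, an increasing family of intermediate algebras is eventually constant.

\item\label{SF2}
If $Q\subseteq N$, then $\cE$ restricts to an expectation $M\cap Q'\to N\cap Q'$, so $[M\cap Q':N\cap Q']\leq[M:N]$.
Taking commutants, $[M\vee Q:N\vee Q]\leq [M:N]$ if $Q\subseteq M'$.
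We use these inequalities only when the new inclusion is an irreducible inclusion of factors.

\item\label{SF3}
There is a \emph{basis} $v\in M$, meaning $\cE(vv^*)=1$ and $x=\cE(xv^*)v$ for all $x\in M$.
It is unique up to $v\mapsto wv$ for a unitary $w\in N$, and $v^*v=[M:N]$.
The \emph{dual canonical endomorphism} $\theta(n):=\cE(vnv^*)$ satisfies $vn=\theta(n)v$ and $\theta\cong\overline\iota\iota$, and it has dimension $[M:N]$.
Writing $v^2=mv$ with $m\in N$ makes $\theta$ a connected Q-system, which determines the extension $M$.

If $Q\subseteq M'$ and $\cE$ extends to an expectation $M\vee Q\to N\vee Q$, then $v$ is a basis for this larger inclusion too.
The index is then unchanged, and $\theta$ extends by the identity on $Q$.
\end{enumerate}
\end{facts}

The next lemma is essentially due to Combes and Delaroche \cite{CD75}.

\begin{lem}\label{lem:CD}
Let $M\subseteq P_0\subseteq P$ be von Neumann algebras, where $M$ is a factor and the range of a faithful expectation on $P$.
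Put $R_0:=M'\cap P_0$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $M\vee R_0\cong M\vt R_0$, and there is a unique expectation $\cE_0:P_0\to M\vee R_0$. It is faithful.
\item If $R_0\subseteq R\subseteq M'\cap P$ and $\cE:P\to M\vee R$ is a faithful expectation, then $\cE|_{P_0}=\cE_0$.
In particular, $[P:M\vee R]\geq[P_0:M\vee R_0]$ when both are irreducible inclusions of finite index.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cE_1:P_0\to M$ be any faithful expectation and $\varphi$ a faithful normal state on $M$.
Then $\varphi\circ\cE_1$ is a faithful product state on $M\vee R_0$, which gives the tensor product decomposition.
Its modular group preserves $M$ and hence $M\vee R_0$.
By \cite{Tak72}, there is an expectation $\cE_0$ onto $M\vee R_0$ preserving this state, and then $\cE_1=\cE_1\circ\cE_0$.
As $M\vee R_0$ contains its relative commutant, the expectation onto it is unique \cite[Thm.~1.5.5]{Con73}.
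This proves (1).

For (2), let $\psi$ be a faithful normal state on $R$ and take $\cE_1:=(\id\otimes\psi)\circ\cE|_{P_0}$.
Then $(\id\otimes\psi)\circ\cE|_{P_0}=\cE_1\circ\cE_0=(\id\otimes\psi)\circ\cE_0$.
These slice maps separate the points of $M\vt R$.
\end{proof}

\subsection{Consequences of the split property}

\begin{lem}\label{lem:split}
For separated regions $E,F$, we have $A(E)\vee\hA(F)\cong A(E)\vt\hA(F)$.
For arcs $K\Subset I$, there is a type $\mathrm I$ factor $T$ with $A(K)\subseteq T\subseteq A(I)$.
\end{lem}
\begin{proof}
Let $\cE:\hA(F)\to A(F)$ be the expectation, and let $\nu$ be multiplication on the algebraic tensor product $A(E)\odot\hA(F)$.
The map $\mu(F)\cE-\id$ is completely positive with range in $A(E)'$.
So every vector state $\omega_\xi$ satisfies
$$
\omega_\xi\circ \nu\leq\mu(F)\,\omega_\xi\circ \nu\circ(\id\otimes\cE).
$$
By \ref{N2}, the right hand side extends to a normal functional on the factor $A(E)\vt\hA(F)$.
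Hence so does the left hand side, and $\nu$ extends to an isomorphism.

Now take $E=K$ and $F=I^c$.
The representations of $A(K)\vt A(I)'$ on $H$ and on $H\otimes H$ both have properly infinite commutant, the first commutant containing $A(I\setminus K)$.
They are therefore unitarily equivalent \cite[\S2.1]{BBC}.
Let $T$ be the image of $B(H)\otimes1$.
\end{proof}

\begin{lem}\label{lem:clean}
For arcs $K\Subset I_0\subseteq I$,
$$
A(I)\cap A(K)'=\big(A(I_0)\cap A(K)'\big)\vee A(I\setminus I_0).
$$
\end{lem}
\begin{proof}
Choose a type I factor $A(K)\subseteq T\subseteq A(I_0)$.
Then $A(I_0)=T\vt R$ with $R:=T'\cap A(I_0)$, and $A(I)=T\vt(R\vee A(I\setminus I_0))$.
Both sides of the claim equal $(T\cap A(K)')\vt(R\vee A(I\setminus I_0))$.
\end{proof}

\section{Local Haag duality}\label{sec:local}

For $a<x<b$, define
$$
C(a,x,b):=A(a,b)\cap A(x,b)'
\qquad\text{and}\qquad
\ell(a,x,b):=[C(a,x,b):A(a,x)].
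$$
The algebra $C(a,x,b)$ lies between $A(a,x)$ and $\hA([a,x))$, so $\ell$ is bounded by \ref{N3}.
It increases with $x$ and with $b$.
The first identity in \eqref{eq:dual} says that $\ell(a,x,b)=1$.
The axioms are symmetric under reflection of the circle, so each statement below has a mirror image.

We first need a one-sided version of Lemma \ref{lem:clean}.

\begin{lem}\label{lem:onesided}
For $a<a'<x<b$, we have $C(a,x,b)=C(a',x,b)\vee A(a,a')$.
\end{lem}
\begin{proof}
Choose $x<x'<b$, and put
$$
M:=A(x',b),\quad Q:=A(a,a'),\quad
P_0:=A(a',b)\cap A(x,x')',\quad P:=A(a,b)\cap A(x,x')'.
$$
Then $M'\cap P_0=C(a',x,b)$ and $M'\cap P=C(a,x,b)$.
There are faithful expectations $P\to A(a,x)\vt M\to M$.
By Lemma \ref{lem:CD}, the expectation $\cE:P\to M\vt C(a,x,b)$ maps $P_0$ onto $M\vt C(a',x,b)$.
By Lemma \ref{lem:clean}, $P=P_0\vee Q$.
Since $Q$ commutes with $P_0$ and lies in the range of $\cE$, that range is $M\vt(C(a',x,b)\vee Q)$.
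Now take the relative commutant of $M$.
\end{proof}

\begin{thm}\label{thm:dense}
Every open arc contains a dual arc.
\end{thm}
\begin{proof}
It suffices to find a subarc on which the first identity in \eqref{eq:dual} holds for all but countably many $x$.
The mirror argument inside that subarc then gives the second.
Fix $b$ in the given arc and a countable dense set $D$.
All points below lie in the given arc, to the left of $b$.

\step{Step 1}
An increasing family $(P_x)$ of von Neumann algebras on $H$ satisfies $P_y=\bigvee_{x<y}P_x$ for all but countably many $y$.

Indeed, the unit ball of $B(H)$ is second countable in the strong topology.
For each exceptional $y$, choose a basic open set $O_y$ which meets $P_y$ but not $\bigvee_{x<y}P_x$.
These sets are distinct for distinct $y$.

Let $G$ be the set of $y$ at which $C(a,\cdot\,,b)$ is left continuous in this sense for all $a\in D$ with $a<y$.
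Then $G$ has countable complement.

\step{Step 2}
Let $\ell_*$ be the supremum of $\ell(a,y,b)$ over $a\in D$ and $y\in G$, and choose such $a,y$ with $\ell(a,y,b)>\ell_*/2$.
The algebras $C(a,x,b)\vee A(a,y)$ increase to $C(a,y,b)$ as $x\uparrow y$.
By \ref{SF1}, there is an $x_0\in(a,y)$ with
\begin{equation}\label{eq:stable}
C(a,x,b)\vee A(x,y)=C(a,y,b)\qquad\forall\, x\in(x_0,y).
\end{equation}

\step{Step 3}
Let $x_0<a'<x<y'<y$ with $a'\in D$ and $x\in G$.
The algebra $Q:=A(a,a')\vee A(x,y)$ commutes with $C(a',x,b)$.
By Lemma \ref{lem:onesided} and \eqref{eq:stable},
$$
C(a',x,b)\vee Q=C(a,y,b),
\qquad\text{whereas}\qquad
C(a',x,y')\vee Q=A(a,y).
$$
So \ref{SF2} gives
$$
\ell_*\geq\ell(a',x,b)=\ell(a',x,y')\,[C(a',x,b):C(a',x,y')]\geq\ell(a',x,y')\,\ell(a,y,b).
$$
Thus $\ell(a',x,y')<2$, and so $\ell(a',x,y')=1$.
Lemma \ref{lem:onesided} removes the restriction $a'\in D$.
The arc $(x_0,y)$ has the required property.
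\end{proof}

\begin{lem}\label{lem:patch}
There is a set $\Theta\subseteq U$ with $U\setminus\Theta$ countable such that
\begin{equation}\label{eq:rel}
A(W)\cap A(W\setminus J)'=A(J)
\end{equation}
whenever $J\subseteq W$ are arcs, every endpoint of $J$ not shared with $W$ lies in $\Theta$, and $\overline{W\setminus J}\subseteq U$.
In particular, every open arc in $U$ is dual.
\end{lem}
\begin{proof}
Cover $U$ by countably many dual arcs, and obtain $\Theta$ by deleting all their exceptional points.
Let $a<x<b$ with $x\in\Theta$ and $[x,b]\subseteq U$.
Subdivide $[x,b]$ as $x=x_0<\dots<x_m=b$, with $x_0,\dots,x_{m-1}\in\Theta$ and each $[x_j,x_{j+1}]$ inside one arc of the cover.
Then $C(a',x_j,x_{j+1})=A(a',x_j)$ for $a'$ close to $x_j$, and so for $a'=a$ by Lemma \ref{lem:onesided}.
Applying this for $j=m-1,\dots,0$ gives $C(a,x,b)=A(a,x)$.
This identity and its mirror image give \eqref{eq:rel}.
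\end{proof}

\section{Modularity of superselection sectors}\label{sec:modular}

A \emph{$\Theta$-arc} is an arc whose endpoints lie in $\Theta$ and whose closure lies in $U$.

\subsection{Sectors on an arc}

\begin{defn}\label{def:sector}
Let $W$ be a $\Theta$-arc.
A normal unital endomorphism of $A(W)$ is \emph{localized} in $J\subseteq W$ if it is the identity on $A(W\setminus J)$.
It is a \emph{superselection sector} on $W$ if for every $\Theta$-arc $J\subseteq W$ it is conjugate, by a unitary in $A(W)$, to one localized in $J$.
We write $\cC(W)$ for the $\mathrm W^*$-category of sectors and intertwiners in $A(W)$.
\end{defn}

\begin{facts}
With \eqref{eq:rel} in place of Haag duality, the usual arguments \cite{GF93,BBC} give the following.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1}
A sector localized in a $\Theta$-arc $J$ preserves $A(J)$.
Intertwiners between two such sectors lie in $A(J)$.
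By additivity, they are exactly the intertwiners of the restrictions to $A(J)$.
\item\label{S2}
$\cC(W)$ is closed under composition, subobjects and countable direct sums.
It has a unique unitary braiding $c$ such that $c_{\rho,\sigma}=1$ when $\rho$ is localized to the left of $\sigma$.
\item\label{S3}
For a $\Theta$-arc $J\subseteq W$, localizing in $J$ and restricting to $A(J)$ is a fully faithful braided tensor functor $\cC(W)\to\cC(J)$.
\end{enumerate}
\end{facts}

\subsection{The inclusion across a gap}

A \emph{pair} $(J_1,J_2)$ consists of two separated $\Theta$-arcs.
Its \emph{gap} is the arc $K$ running from the end of $J_1$ to the start of $J_2$, which need not lie in $U$.
We define
$$
N(J_1,J_2):=A(J_1)\vt A(J_2)
\qquad\subseteq\qquad
B(J_1,J_2):=A(J_1KJ_2)\cap A(K)',
$$
and write $\beta$ for the index. It is at most $\mu(J_1\cup J_2)$.

\begin{lem}\label{lem:mono}
Let $N\subseteq B$ and $\widetilde N\subseteq\widetilde B$ belong to pairs with $J_i\subseteq\widetilde J_i$.
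Then $B\subseteq\widetilde B$ and $\widetilde\beta=\beta\cdot[\widetilde B:B\vee\widetilde N]$.
If the two gaps coincide, then $\widetilde\beta=\beta$.
Whenever $\widetilde\beta=\beta$, a basis for $N\subseteq B$ is a basis for $\widetilde N\subseteq\widetilde B$.
\end{lem}
\begin{proof}
Let $Q:=A(\widetilde J_1\setminus J_1)\vee A(\widetilde J_2\setminus J_2)$.
By \eqref{eq:rel}, $\widetilde B\cap Q'=B$ and $\widetilde N\cap Q'=N$.
So the expectation $\widetilde B\to\widetilde N$ extends the expectation $B\to N$.
By \ref{SF3}, a basis for $N\subseteq B$ is a basis for $\widetilde N\subseteq B\vee\widetilde N$.
If the gaps coincide, $\widetilde B=B\vee Q$ by Lemma \ref{lem:clean}.
\end{proof}

We may therefore write $\beta=\beta(K)$.

\begin{lem}\label{lem:const}
The index $\beta(K)$ is the same for all $\Theta$-arcs $K$ in a component of $U$.
For consecutive $\Theta$-arcs $J_0,J_1,K,J_2$,
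\begin{equation}\label{eq:nondeg}
A(J_1KJ_2)\cap B(J_0,K)'=N(J_1,J_2).
\end{equation}
\end{lem}
\begin{proof}
Put $L:=(J_1KJ_2)^c$.
The commutant of $N(J_1,J_2)\subseteq B(J_1,J_2)$ is the inclusion
$$
A(K)\vt\hA(L)\subseteq N(J_1,J_2)',
$$
which has index $\beta(K)$.
The algebra $P:=B(J_0,K)\vee\hA(L)$ is intermediate.
By \eqref{eq:rel}, $A(K)'\cap B(J_0,K)=A(J_0)\subseteq\hA(L)$.
Lemma \ref{lem:CD} with $M=A(K)$, $P_0=B(J_0,K)$ and $R=\hA(L)$ gives
$$
\beta(K)\geq[P:A(K)\vt\hA(L)]\geq\beta(J_1).
$$
The mirror argument gives $\beta(J_1)\geq\beta(K)$.
Hence $P=N(J_1,J_2)'$, which is \eqref{eq:nondeg}.
Moreover $\beta$ agrees on adjacent $\Theta$-arcs whose union is an arc, and any two $\Theta$-arcs in a component are joined by a chain of these.
\end{proof}

\subsection{Sectors are semisimple}

\begin{nota}\label{nota:u}
Given a $\Theta$-arc $W$, choose a pair $(J_1,J_2)$ with $J_1KJ_2\subseteq W$.
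Write $M_i:=A(J_i)$, and let $N\subseteq B$ be the inclusion of the pair, with index $\beta$.
By \eqref{eq:rel}, $M_1'\cap B=M_2$.
For $\rho\in\cC(W)$, choose copies $\rho_i$ localized in $J_i$ and a unitary \emph{transporter} $u$ with $\Ad(u)\circ\rho_1=\rho_2$.
It lies in $A(J_1KJ_2)$ and commutes with $A(K)$, so $u\in B$.
Moreover,
\begin{equation}\label{eq:u}
u\rho_1(x)u^*=x\quad(x\in M_1),
\qquad\qquad
uyu^*=\rho_2(y)\quad(y\in M_2).
\end{equation}
\end{nota}

\begin{prop}\label{prop:ss}
Every $\rho\in\cC(W)$ is a direct sum of simple sectors.
If $\rho$ is simple, then $\rho_i(M_i)\subseteq M_i$ has finite index for $i=1,2$.
\end{prop}
\begin{proof}
By \eqref{eq:u}, $\rho_1(M_1)'\cap B=u^*M_2u$.
The expectation $B\to N$ maps this algebra onto $\End(\rho_1)\vt M_2$.
Conjugate by $u$ and write $\rho=\rho_2$.
We obtain an expectation
$$
\cE_\rho:M_2\longrightarrow\End(\rho)\vee\rho(M_2)\cong\End(\rho)\vt M_2
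$$
with $\beta\cE_\rho-\id$ completely positive.
This and its mirror image prove the second claim.

For the first claim, it suffices to show that $\End(\rho)$ always has a minimal projection.
Suppose it has none.
The unitaries $g_k:=c_{\rho,\rho^k}\in\End(\rho^{k+1})\subseteq M_2$ satisfy $g_kt=\rho^k(t)g_k$ for $t\in\End(\rho)$.
For $k<l$, $g_k$ commutes with $\rho^l(t)$.
So $z:=\cE_\rho(g_k^*g_l)$, viewed in $\End(\rho)\vt M_2$, satisfies
$$
z(t\otimes1)=(1\otimes\rho^{l-1}(t))z.
$$
Let $y\in\End(\rho)$ be the slice of $z$ by the functional $\langle\eta,\,\cdot\,\xi\rangle$.
For every projection $p\in\End(\rho)$,
$$
\|yp\|\leq\|z\|\,\|\xi\|\,\|\rho^{l-1}(p)\eta\|.
$$
If $y\neq0$, then for small $\varepsilon>0$ there are non-zero projections $p_j\leq 1_{[\varepsilon,\infty)}(|y|)$ tending strongly to $0$.
They satisfy $\|yp_j\|\geq\varepsilon$, contradicting the last bound.
Hence $z=0$, and $\cE_\rho(g_k^*g_l)=\delta_{kl}$.

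The positive $n\times n$ matrix $(g_k^*g_l)$ has norm $n$, and $\cE_\rho$ maps it to the identity.
Complete positivity gives $n\leq\beta$ for every $n$, which is absurd.
\end{proof}

\begin{prop}\label{prop:product}
Let $(W_1,W_2)$ be a pair such that all pairs $(J_1,J_2)$ with $J_i\subseteq W_i$ have the same index.
Then the dual canonical endomorphism of $N(W_1,W_2)\subseteq B(W_1,W_2)$ is a finite sum
$$
\theta\cong\bigoplus_j\rho_j\otimes\sigma_j
\qquad\text{with $\rho_j\in\cC(W_1)$ and $\sigma_j\in\cC(W_2)$ simple.}
$$
Localizing the $\rho_j$ in $J_1$ and the $\sigma_j$ in $J_2$ and restricting gives the decomposition for $(J_1,J_2)$.
\end{prop}
\begin{proof}
Write $\widetilde N:=N(W_1,W_2)$.
By Lemma \ref{lem:mono} and \ref{SF3}, we may choose $\theta$ to extend the dual canonical endomorphism of any given $(J_1,J_2)$, and to be the identity on $A(W_1\setminus J_1)\vee A(W_2\setminus J_2)$.
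By \eqref{eq:rel}, intertwiners between endomorphisms localized in this way lie in $N(J_1,J_2)$.
So the last claim follows from the first, and each irreducible summand $\theta_0$ of $\theta$ can be localized in every $(J_1,J_2)$.

Restrict $\theta_0$ to a homomorphism $A(W_1)\to A(W_1)\vt B(H)$.
A Cuntz family of isometries in $A(J_1)$ identifies the target with $A(W_1)$, and different families give unitarily conjugate identifications.
The restriction thus becomes a sector on $W_1$.
By Proposition \ref{prop:ss}, it contains a simple sector $\rho$.

Let $\cK\neq0$ be the Hilbert space of $s\in A(W_1)\vt B(\bbC,H)$ with $\theta_0(a)s=s\rho(a)$ for all $a\in A(W_1)$.
It carries commuting normal actions of $1\otimes A(W_2)'$ and $\theta_0(A(W_2))$.
The latter algebra is properly infinite, so there is an $A(W_2)'$-linear unitary $V:H\to\cK$.
Define an isometry $t$ by $t(\xi\otimes\eta):=(V\eta)\xi$.
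It lies in $A(W_1)\vt B(H)$ and commutes with $1\otimes A(W_2)'$, so $t\in\widetilde N$.
Also $\theta_0(a)t=t(\rho(a)\otimes1)$.

The projection $tt^*$ is the $\rho$-isotypic projection, so it commutes with $\theta_0(\widetilde N)$ and equals $1$.
Then $\Ad(t^*)\circ\theta_0$ maps $A(W_2)$ into $(\rho(A(W_1))\otimes1)'\cap\widetilde N=1\otimes A(W_2)$.
Hence $\theta_0\cong\rho\otimes\sigma$ for an irreducible endomorphism $\sigma$.
Exchanging the two arcs gives $\theta_0\cong\rho'\otimes\sigma'$ with $\sigma'\in\cC(W_2)$ simple.
Slicing a unitary intertwiner shows that $\sigma\cong\sigma'$.
\end{proof}

\subsection{The braiding is non-degenerate}

\begin{thm}\label{thm:modular}
For each $\Theta$-arc $W$, the finite direct sums of simple sectors form a unitary modular tensor category of global dimension $\beta(W)$.
The functors in \ref{S3} are equivalences.
\end{thm}
\begin{proof}
We use Notation \ref{nota:u} and regard $\rho_i$ as an endomorphism of $M_i$.
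Let $\iota:N\hookrightarrow B$ have dual canonical endomorphism $\theta$.
By Lemma \ref{lem:const}, Proposition \ref{prop:product} applies to all pairs used below.

\step{Step 1}
Let $\rho\in\cC(W)$ be simple, and let $\tau$ be an irreducible finite index endomorphism of $M_2$.
By \eqref{eq:u} and $M_1'\cap B=M_2$,
$$
\Hom\big(\iota(\rho_1\otimes\id),\iota(\id\otimes\tau)\big)=\Hom(\rho_2,\tau)\,u.
$$
By Frobenius reciprocity, $\overline{\rho_1}\otimes\tau$ occurs in $\theta$ once if $\tau\cong\rho_2$, and not at all otherwise.
Here $\overline{\rho_1}$ is a conjugate endomorphism of $M_1$, not yet known to come from a sector.

\step{Step 2}
Choose a short $\Theta$-arc $J_3$ just to the right of $W$ and separated from it.
Let $\widetilde J_2$ be the arc from the start of $J_2$ to the end of $J_3$.
Proposition \ref{prop:product} for $(J_1,\widetilde J_2)$ shows that the decompositions for $(J_1,J_2)$ and $(J_1,J_3)$ have the same left tensor factors.
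The same proposition for $(W,J_3)$ shows that these factors are restrictions of simple objects of $\cC(W)$.

Since $\theta$ is self-conjugate, its set of left tensor factors is closed under conjugation.
With Step 1 we obtain
\begin{equation}\label{eq:LR}
\theta\cong\bigoplus_{[\rho]}\overline{\rho_1}\otimes\rho_2,
\end{equation}
summed over all classes of simple sectors.
So there are finitely many classes, and each $\overline{\rho_1}$ is the restriction of a sector.
By \ref{S1}, every simple sector has a dual, and $\dim\rho=\dim\rho_1=\dim\rho_2$.
Taking dimensions in \eqref{eq:LR} gives $\sum_{[\rho]}\dim(\rho)^2=\beta$.
By Lemma \ref{lem:const}, the fully faithful functors in \ref{S3} connect fusion categories of equal dimension, so they are equivalences.

\step{Step 3}
The algebra $B$ is generated by $N$ and the transporters.
Indeed, Step 1 applies equally to the algebra $B_0$ which they generate.
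Its dual canonical endomorphism therefore contains every summand of \eqref{eq:LR}, so $[B_0:N]\geq\beta$.

\step{Step 4}
Let $\rho$ be simple with $c_{\sigma,\rho}c_{\rho,\sigma}=1$ for all $\sigma$.
Choose consecutive $\Theta$-arcs $J_0,J_1,K,J_2$ in $W$.
Let $u$ transport $\rho$ from $J_1$ to $J_2$, and let $w$ transport a sector $\sigma$ from $J_0$ to $K$.
Write $\sigma_K$ for the copy localized in $K$.

We have $c_{\rho_1,\sigma_K}=1=c_{\sigma_K,\rho_2}$, and by naturality $c_{\sigma_K,\rho_1}=u^*\sigma_K(u)$.
Hence $\sigma_K(u)=u$.
The copy of $\sigma$ localized in $J_0$ also fixes $u$, so $wu=uw$.
As $u$ also commutes with $A(J_0)$ and $A(K)$, Step 3 shows that it commutes with $B(J_0,K)$.
By \eqref{eq:nondeg}, $u\in M_1\vt M_2$.
By \eqref{eq:u}, a non-zero slice of $u$ intertwines $\rho_1$ with the identity.
So $\rho$ is trivial, and the braiding is non-degenerate.
\end{proof}

From now on $\cC(W)$ denotes this modular category, and $\cC_I$ denotes its equivalence class for $W$ in the component $I$.

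\begin{rem}\label{rem:BBC}
Suppose Haag duality holds for all arcs whose endpoints avoid a countable set.
Lemma \ref{lem:onesided} then gives $U=S^1$, and we may delete that countable set from $\Theta$.
Restriction is a fully faithful braided functor from the sectors of \cite{BBC} localized in a $\Theta$-arc $J$ to the sectors on $J$.
It is essentially surjective: by Theorem \ref{thm:modular}, a sector on $J$ extends to every larger $\Theta$-arc, and it can be transported into any subarc of $J$.
\end{rem}

\section{Domain walls and point defects}\label{sec:walls}

\subsection{Witt equivalence across walls}

\begin{thm}\label{thm:witt}
For components $I_1\neq I_2$ of $U$, the category $\cC_{I_1}^{\mathrm{rev}}\boxtimes\cC_{I_2}$ contains a Lagrangian algebra.
\end{thm}
\begin{proof}
The index $\beta$ is bounded on gaps which start in $I_1$ and end in $I_2$.
Choose such a gap $K_0$ for which $\lambda:=\beta(K_0)$ exceeds half the supremum.
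By Lemma \ref{lem:mono} and \ref{SF1}, $\beta=\lambda$ on all smaller such gaps.
Choose $\Theta$-arcs $W_i\subseteq I_i\cap K_0$.
By Proposition \ref{prop:product}, the pair $(W_1,W_2)$ gives a connected Q-system $\theta$ of dimension $\lambda$ in $\cC(W_1)\boxtimes\cC(W_2)$.

Choose consecutive $\Theta$-arcs $J_0,J_1$ in $W_1$ and $J_2,J_3$ in $W_2$.
Let $K$ be the gap of $(J_1,J_2)$.

\step{Step 1}
The Q-system is commutative.

Take bases $v\in B(J_1,J_2)$ and $v'\in B(J_0,J_3)$.
Both are bases for $(W_1,W_2)$, so $v'=wv$ for a unitary $w\in N(W_1,W_2)$.
They commute, since $v\in A(J_1KJ_2)$.
Thus $\theta(w)v^2=wv^2$, that is, $w^*\theta(w)m=m$.
The unitary $w$ transports $\theta$ to the left in $W_1$ and to the right in $W_2$.
So $w^*\theta(w)$ is the braiding of $\theta$ with itself in $\cC(W_1)^{\mathrm{rev}}\boxtimes\cC(W_2)$.

\step{Step 2}
We have $\lambda^2\geq\dim\cC_{I_1}\cdot\dim\cC_{I_2}$.

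Put $W:=J_0J_1KJ_2J_3$ and $L:=(J_1KJ_2)^c$, and consider
$$
N_0:=A(J_0\cup K\cup J_3)\quad\subseteq\quad P:=A(W)\cap N(J_1,J_2)'.
$$
The inclusion $A(K)\vt\hA(L)\subseteq N(J_1,J_2)'$ has index $\lambda$.
Apply \ref{SF2} with $Q=A(W)'\subseteq\hA(L)$ to get $[P:A(K)\vee B(J_0,J_3)]\leq\lambda$.
Also $[A(K)\vee B(J_0,J_3):N_0]\leq\lambda$ by \ref{SF2}.
Hence $[P:N_0]\leq\lambda^2$.

For a lower bound, put $P_1:=A(J_0J_1K)\cap A(J_1)'$, so that $N_0\subseteq P_1\vt A(J_3)\subseteq P$.
Let $K_1$ and $K_2$ be $\Theta$-arcs at the start and at the end of $K$.
By \eqref{eq:rel},
$$
A(J_0)'\cap B(J_0,K_1)=A(K_1)
\qquad\text{and}\qquad
A(J_3)'\cap B(K_2,J_3)=A(K_2).
$$
Apply Lemma \ref{lem:CD} to $B(J_0,K_1)\subseteq P_1$ with $M=A(J_0)$ and $R=A(K)$, and then to $B(K_2,J_3)\subseteq P$ with $M=A(J_3)$ and $R=P_1$.
This gives
$$
[P_1\vt A(J_3):N_0]=[P_1:A(J_0\cup K)]\geq\beta(J_1),
\qquad
[P:P_1\vt A(J_3)]\geq\beta(J_2).
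$$
The claim follows from Theorem \ref{thm:modular}.

\step{Step 3}
A connected commutative Q-system in a modular category $\mathcal D$ has squared dimension at most $\dim\mathcal D$, with equality exactly when it is Lagrangian \cite{DMNO13}.
So $\theta$ is Lagrangian.
\end{proof}

\subsection{Nets without walls}

\begin{thm}\label{thm:defect}
Suppose $U=S^1$.
Then $\mu:=\mu(W)$ is the same for all $\Theta$-arcs $W$.
The inclusion $\iota:A(W)\hookrightarrow\hA(W)$ defines a Q-system in $\cC(W)$ whose category of modules $\cM$ is invertible, and $\iota$ is a simple object of $\cM$ of dimension $\sqrt\mu$.

Suppose moreover that $\cM$ is trivial, and fix a $\Theta$-arc $J$.
Then there are a simple $\rho\in\cC(J)$ and an isomorphism $\alpha:A(J)\to\hA(J)$ such that $\alpha\circ\rho$ is the inclusion.
The net
$$
A_0(E):=\alpha(A(E\cap J))\vee A(E\setminus J)
$$
satisfies Haag duality for all $\Theta$-arcs.
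\end{thm}
\begin{proof}
\step{Step 1}
Let $J\subseteq W$ be $\Theta$-arcs and $Q:=A(W\setminus J)$.
Then $\hA(W)\cap Q'=\hA(J)$ by additivity, and $A(W)\cap Q'=A(J)$ by \eqref{eq:rel}.
The commutant of \eqref{eq:rel} for $W^c\subseteq J^c$ reads
\begin{equation}\label{eq:gen}
\hA(W)=\hA(J)\vee A(W\setminus J).
\end{equation}
By \ref{SF2} and \ref{SF3}, a basis for $A(J)\subseteq\hA(J)$ is a basis for $\iota$.
So $\mu$ is constant, and the dual canonical endomorphism $\theta$ of $\iota$ is a sector on $W$.
The category $\cM$ consists of the finite sums of summands of the homomorphisms $\iota\sigma$ for $\sigma\in\cC(W)$ \cite{BKLR15}.

\step{Step 2}
Recall the two $\alpha$-induction functors $\sigma\mapsto\sigma^\pm$ from $\cC(W)$ to the category of $\theta$-bimodules \cite{LR95,BE98}.
The endomorphisms $\sigma^\pm$ of $\hA(W)$ extend $\sigma$.
If $\sigma$ is localized in $J$, then one of them fixes a basis $v\in\hA(K)$ for a $\Theta$-arc $K$ to the left of $J$, and the other does so for $K$ to the right.
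The module category $\cM$ is invertible exactly when both functors are equivalences \cite{ENO10}.

Take $J\Subset W$ and $\psi\in\Hom(\id,\sigma^\pm)\subseteq\hA(W)$.
Then $\psi$ commutes with $A(J^c)$ and with $v$, and hence with $\hA(K)=A(K)v$.
By \eqref{eq:gen} for $K\subseteq J^c$, these algebras generate $\hA(J^c)=A(J)'$.
So $\psi\in A(J)$, and $\Hom(\id,\sigma^\pm)=\Hom(\id,\sigma)$.
By Frobenius reciprocity, both functors are fully faithful.
The bimodule category has the same global dimension as $\cC(W)$, so both are equivalences.

\step{Step 3}
Suppose $\cM$ is trivial, and work first with $W=J$.
Then $\cM$ has an object of dimension one, which is an isomorphism $\alpha:A(J)\to\hA(J)$ contained in $\iota\overline\rho$ for some simple $\rho$.
By Frobenius reciprocity, $\iota$ is contained in the irreducible homomorphism $\alpha\rho$.
After conjugating $\alpha$ by a unitary, $\iota=\alpha\rho$.

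Let $W\supseteq J$ be a $\Theta$-arc.
By Theorem \ref{thm:modular}, $\rho$ extends to a sector on $W$ localized in $J$.
The two extensions $\rho:A(W)\to A(W)$ and $\iota:A(W)\to\hA(W)$ have bases in $A(J)$ and $\hA(J)$ which correspond under $\alpha$.
Their dual canonical endomorphisms agree on $A(J)$ and are trivial on $A(W\setminus J)$, so their Q-systems coincide.
Hence $\alpha$ extends to an isomorphism $\alpha_W:A(W)\to\hA(W)$ which is the identity on $A(W\setminus J)$.
For a $\Theta$-arc $K\subseteq W$,
$$
A_0(K^c)'=\hA(W)\cap\alpha_W(A(W\setminus K))'=\alpha_W\big(A(W)\cap A(W\setminus K)'\big)=A_0(K).
$$
For an arbitrary $\Theta$-arc $K$, either $K$ or $K^c$ lies in some such $W$.
\end{proof}

\section{Quantum spin systems}\label{sec:spin}

We return to a pure state $\omega$ satisfying \ref{MI}.
The bound in \ref{MI} extends to infinite sets, since mutual information is the supremum of its values on finite subsets.
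Purity of $\omega$ gives \ref{N1}.

\subsection{The split property}

\begin{lem}\label{lem:N2}
Each $A(E)$ is properly infinite, and \ref{N2} holds.
\end{lem}
\begin{proof}
If the factor $A(E)$ were finite, $\omega$ would be quasi-equivalent to the trace on $\fA_{\Lambda_E}$.
The entropy of an $n\times n$ square $X\subset\Lambda_E$ would then tend to $n^2\log d$ as $X$ moves to infinity \cite[Cor.~2.6.11]{BR87}.
But $2S(X)=\MI(X:X^c)\leq4n\sum_{k\geq1}f(k)$, a contradiction for large $n$.

For separated $E,F$, there is a $\kappa>0$ with $\dist(x,\Lambda_F)\geq\kappa|x|$ for all $x\in\Lambda_E$.
So $\MI(\Lambda_E:\Lambda_F)<\infty$.
On $\fA_{\Lambda_E\cup\Lambda_F}$, the state $\omega$ thus has finite relative entropy with respect to the product of its marginals.
It is therefore normal in the GNS representation of that product \cite{OP93}.
Both are factor states, so they are quasi-equivalent, which is \ref{N2}.
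\end{proof}

\subsection{Finiteness of the index}

Fix a region $E$ with $n$ components.
For $v\in\Gamma$, let $h(v)$ be the angle between $v$ and the nearest endpoint of $E$.
For $r>0$, partition $\Gamma$ into
\begin{equation}\label{eq:five}
\begin{aligned}
X_1&:=\{|v|<r\},
& X_2&:=\Lambda_E\cap\{r\leq|v|<r(1+h/2)\},\\
X_4&:=\{|v|\geq r(1+h)\},
& X_3&:=\Lambda_E\cap\{r(1+h/2)\leq|v|<r(1+h)\},\\
&& X_5&:=\Lambda_{E^c}\cap\{r\leq|v|<r(1+h)\}.
\end{aligned}
\end{equation}
Thus $X_2\cup X_3\cup X_5$ is an annulus pinched at $2n$ points.
Around each of these points the five sets occur in the cyclic order $X_1,\dots,X_5$.
Only $X_4$ is infinite, so $\Omega$ is a five-party pure state with finite entropies.

\begin{lem}\label{lem:cmi}
There is a constant $c$, depending only on $f$, such that $\MI(X_1:X_4\,|\,X_2X_3)\leq nc$ for all $r$.
\end{lem}
\begin{proof}
Abbreviate $X_i$ to $i$, with indices modulo $5$.
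By purity, $S_{i+2,i+3}$ can be computed from two mutual informations:
$$
S_{i+2,i+3}=S_{i-1}+S_{i+1}-S_i+\MI(i:i+2,i+3)-\MI(i-1:i+1).
$$
Also by purity, $\MI(1:4\,|\,23)=S_{45}+S_{51}-S_{23}-S_5$.
On substituting the first formula for $i=2,3,5$, the single-party entropies cancel, and we get
\begin{align*}
\MI(1:4\,|\,23)
&=\MI(2:45)-\MI(1:3)+\MI(3:51)-\MI(2:4)-\MI(5:23)+\MI(1:4)\\
&\leq\MI(2:45)+\MI(3:51)+\MI(1:4).
\end{align*}
By \ref{MI} and Lemma \ref{lem:geom}, each of the last three terms is at most
$$
2n\sup_{p\in\mathbb R^2}\sum_{v\in\Gamma}f(|v-p|/17)<\infty.\qedhere
$$
\end{proof}

Let $\Fid$ denote the transition probability of two positive functionals, that is, the squared fidelity.
It increases under restriction to subalgebras.
By Alberti's formula \cite{Alb83},
$$
\Fid(\varphi,\psi)=\inf\{\varphi(x)\psi(x^{-1}): x \text{ positive and invertible}\},
$$
so it is weak* upper semicontinuous.
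For normal $\varphi$, it depends only on the normal part of $\psi$.

\begin{prop}\label{prop:N3}
We have $[\hA(E):A(E)]\leq e^{nc}$.
\end{prop}
\begin{proof}
Write $N:=A(E)$, $M:=\hA(E)$ and $Y:=X_2\cup X_3$.

\step{Step 1}
Let $\varphi$ be the vector state of $\pi(u)\Omega$ for a finitely supported unitary $u$.
For large $r$, $u$ is supported in $X_1$, so Lemma \ref{lem:cmi} holds for $\varphi$.
The state of $X_4$ has finite rank.
By the Fawzi--Renner theorem \cite{FR15}, there is a channel $\cR$ from $Y$ to $YX_4$ with
$$
\Fid\big(\varphi_{X_1YX_4},(\id\otimes\cR)(\varphi_{X_1Y})\big)\geq e^{-nc}.
$$
The algebra $M$ commutes with the sites of $X_5$ and of $X_1\setminus\Lambda_E$.
So it acts on the tensor factor belonging to $(X_1\cap\Lambda_E)\cup Y\cup X_4$.
The adjoint of $\id\otimes\cR$ therefore restricts to a unital completely positive map $\Phi_r:M\to N$.
This map is bimodular over $\pi(\fA_{X_1\cap\Lambda_E})$, and $\Fid(\varphi|_M,\varphi\circ\Phi_r)\geq e^{-nc}$.

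\step{Step 2}
Let $\Phi$ be a pointwise weak limit point of $\Phi_r$ as $r\to\infty$, and let $\Phi_0$ be its normal part.
Then $\Phi_0:M\to N$ is normal, completely positive and $\pi(\fA_{\Lambda_E})$-bimodular, hence $N$-bimodular.
Moreover $\Fid(\varphi|_M,\varphi\circ\Phi_0)\geq e^{-nc}$.
So $\Phi_0(1)$ is a scalar in $(0,1]$, and $\cE:=\Phi_0/\Phi_0(1)$ is an expectation onto $N$.
By irreducibility, $\cE$ is faithful and independent of $u$.
The vectors $\pi(u)\Omega$ are dense in the unit sphere, by Kadison transitivity.
Thus
$$
\Fid(\varphi|_M,\varphi\circ\cE)\geq e^{-nc}\qquad\text{for every vector state }\varphi.
$$

\step{Step 3}
For a non-zero projection $p\in M$, choose $\varphi$ with $\varphi(p)=1$.
Then $\|\cE(p)\|\geq\varphi(\cE(p))\geq e^{-nc}$.
By the spectral theorem, $\|\cE(y)\|\geq e^{-nc}\|y\|$ for all positive $y\in M$.
Given $x\geq0$, apply this to $y=(\cE(x)+\varepsilon)^{-1/2}x(\cE(x)+\varepsilon)^{-1/2}$ and let $\varepsilon\to0$.
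We get $x\leq e^{nc}\cE(x)$.
This Pimsner--Popa inequality bounds the index by $e^{nc}$ \cite{PP86,Lon89}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A}--\ref{D}]
By Lemma \ref{lem:N2} and Proposition \ref{prop:N3}, $A$ is a net of finite index.
Theorem \ref{A} now follows from Proposition \ref{prop:N3}, Theorem \ref{thm:dense} and Lemma \ref{lem:patch}.
Theorem \ref{B} follows from Proposition \ref{prop:ss} and Theorem \ref{thm:modular}, since $\beta\leq e^{2c}$.
Theorem \ref{C} is Theorem \ref{thm:witt} for $I_1\neq I_2$, and for $I_1=I_2$ it holds for every modular category.

For Theorem \ref{D}, apply Theorem \ref{thm:defect} with $X=\iota$.
Invertible module categories over a modular category correspond bijectively to its braided autoequivalences \cite[Thm.~1.1]{ENO10}.
When $\phi$ is trivial, define $\pi_0$ to be $\alpha\circ\pi$ on $\fA_{\Lambda_J}$ and $\pi$ on $\fA_{\Lambda_{J^c}}$.
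Its net of cone algebras is $A_0$, and $\pi$ is obtained from $\pi_0$ by applying the simple sector $\alpha\rho\alpha^{-1}$.
\end{proof}

\begin{ex}\label{ex:wedge}
Suppose $\omega$ factorizes over any two sets at distance greater than $w$.
Deleting a site lowers the mutual information by at most $2\log d$, so \ref{MI} holds with $f=2\log d\cdot 1_{[0,w]}$.
This class of states is closed under stacking and finite depth circuits.
It contains the toric code ground state.
It also contains the state which is the toric code with free boundary on a wedge and a product state elsewhere.

For the latter state, the net agrees with that of the toric code on arcs inside the wedge, and with that of a product state on arcs outside.
The categories are $Z(\mathsf{Vec}_{\bbZ/2})$ \cite{Naa11,Naa12,Naa13} and $\mathsf{Vec}$, so both edges of the wedge are walls.
Thus `dense' cannot be improved to `all of $S^1$' in Theorem \ref{A}.
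\end{ex}

\appendix
\section{A geometric estimate}

\begin{lem}\label{lem:geom}
In the notation of \eqref{eq:five}, let $Z$ be the set of $2n$ points of modulus $r$ on the boundary rays of $\Lambda_E$.
Let $(X,X')$ be one of $(X_2,X_4\cup X_5)$, $(X_3,X_5\cup X_1)$ and $(X_1,X_4)$.
Then $\dist(x,Z)\leq17\dist(x,X')$ for all $x\in X$.
\end{lem}
\begin{proof}
Put $g(v):=|v|-r$ and $s(v):=rh(v)$, so that $\dist(v,Z)\leq|g(v)|+s(v)$.
Let $x\in X$, $z\in X'$ and $\delta:=|x-z|$.
Then $|g(x)-g(z)|\leq\delta$.
At least one of $x,z$ has modulus at least $r$, so the angle between them is at most $\pi\delta/r$.
Hence $|s(x)-s(z)|\leq\pi\delta$.
Note that $0\leq g\leq s$ on $X_2\cup X_3$.
\begin{itemize}
\item If $x\in X_2\cup X_3$ and $z\in X_5$, a boundary ray lies between them, so $s(x)\leq\pi\delta$.
\item If $x\in X_2$ and $z\in X_4$, then $\delta\geq s(z)-s(x)/2\geq s(x)/2-\pi\delta$.
\item If $x\in X_3$ and $z\in X_1$, then $\delta\geq g(x)\geq s(x)/2$.
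\item If $x\in X_1$ and $z\in X_4$, then $\delta\geq s(z)+|g(x)|\geq s(x)+|g(x)|-\pi\delta$.
\end{itemize}
In every case, $|g(x)|+s(x)\leq4(1+\pi)\delta\leq17\delta$.
\end{proof}

\end{document}
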